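\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\slab}{\mathrm{slab}}

\title{An Almost-Linear Time Exact Algorithm for\\ Many-To-Many Point Matching in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ and $T$ be planar point sets with $n$ points in all. The minimum-cost many-to-many matching problem asks for a set of pairs in $S\times T$ that covers every point and has the least total Euclidean length. Bandyapadhyay, Maheshwari and Smid solved it exactly in $O(n^2\cdot poly(\log n))$ time. Park and Oh recently obtained $O(n^{3/2}\log\Delta\cdot poly(\log n))$ time for points on a $\Delta\times\Delta$ integer grid. In this paper, we give an exact algorithm with expected running time $n^{1+o(1)}$ on the real RAM. The coordinates may be arbitrary real numbers, and nothing is assumed about the spread or about general position. The exponent is optimal. The same bound holds for matching with arbitrary point penalties, and hence for Euclidean bipartite perfect matching in the plane.
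\end{abstract}

\section{Introduction}
Consider two sets $S$ and $T$ of points in the plane with $|S|+|T|=n$. A \emph{many-to-many matching} is a set of pairs $(p,q)\in S\times T$ in which every point occurs at least once. Its \emph{cost} is the sum of the Euclidean distances $d(p,q)$ of its pairs. Finding one of minimum cost is the minimum-weight edge cover problem on a complete bipartite graph. Eiter and Mannila \cite{EM} introduced it as a way of comparing point sets. Colannino et al.\ \cite{Col} gave an optimal $O(n\log n)$ time algorithm for points on a line, and asked about the plane.

Bandyapadhyay, Maheshwari and Smid \cite{BMS} answered with an exact algorithm that takes $O(n^2\cdot poly(\log n))$ time, and an approximation scheme that takes roughly $n^{3/2}$ time. Approximation is now well understood. Bandyapadhyay and Xue \cite{BX} achieve $O_\epsilon(n\log n)$ time, and Oh, Park and Song \cite{OPS} achieve $O(n\cdot poly(\log n,1/\epsilon))$ time, even with arbitrary penalties for unmatched points. Exact algorithms have lagged behind. Park and Oh \cite{PO} obtain $O(n^{3/2}\log\Delta\cdot poly(\log n))$ time when the coordinates are integers in $[1,\Delta]$, but we know of no published improvement on \cite{BMS} for general inputs. Bipartite perfect matching has a similar history. The best published general bound is near-quadratic \cite{AES,Kap}, and faster algorithms are known for integer coordinates \cite{Sha} and for random points \cite{GRS}.

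\subsection{Our Results and Techniques}
We solve minimum-cost many-to-many matching in the plane exactly in $n^{1+o(1)}$ expected time, for all real inputs (Theorem~\ref{thm:main}). The algorithm also solves matching with penalties and bipartite perfect matching. We do not remove the $n^{o(1)}$ factor that separates this bound from the $\Omega(n\log n)$ lower bound of \cite{Col}, and our algorithm is randomized.

Next, we outline the method. Like van den Brand et al.\ \cite{vdB}, we improve a dual solution of a flow problem by approximate minimum-ratio cuts. Two obstacles have to be overcome: there are quadratically many pairs, and real costs can involve any number of numerical scales.

For the first obstacle, we divide the pairs into a few \emph{cells} and represent each cell by a small network that underestimates its distances. If the segments of two cells cross, exchanging partners saves at least the amount that was underestimated. Thus, the error of a cell is harmless as long as it lies in a triangle of crossing cells that carries comparable flow. When a cell loses this protection, we replace it by a smaller subproblem. A suitable barrier function ensures that the cells replaced for this reason never include many pairwise crossing ones. Such a nearly planar family can be covered by subproblems whose total size is almost that of the parent. The proof combines Willard's partitions \cite{Wil} with a coloring theorem of Fox and Pach \cite{FP}, and the cover is chosen by online set cover \cite{Alon}. All of this depends only on the order of points and lines, so the spread plays no role.

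For the second obstacle, we delete arcs of large slack, an idea that goes back to Tardos \cite{Tar}. We then maintain a potential under which almost all remaining costs are negligible at the current scale. Passing through a scale takes time that is charged to the arcs about to be deleted. Here we use rebuilding in levels, as in \cite{Chen,vdB}, and expander decomposition to satisfy most of a system of difference equations, in the spirit of \cite{Tre}.

Section~\ref{sec:exact} gives the algorithm, using two lemmas that are proved in Sections~\ref{sec:geo} and~\ref{sec:DS}.

\section{Preliminaries}
We use the real RAM with square roots, in which sums of distances can be compared exactly. We assume that $n$ is large. \emph{With high probability} means with probability $1-n^{-C}$ for any desired constant $C$. For weights $u\ge0$, let $\|s\|_u=\sum_e u_e|s_e|$.

In \emph{matching with penalties}, every point has a non-negative real penalty. We seek a matching that minimizes its length plus the penalties of the unmatched points. This is an uncapacitated flow problem on a network $G_0$ with vertex set $S\cup T\cup\{o\}$. For $p\in S$ and $q\in T$, it has an arc $(p,q)$ of cost $d(p,q)$, and arcs $(p,o)$ and $(o,q)$ whose costs are the penalties. The supply $b^0$ is $1$ on $S$, $-1$ on $T$, and $|T|-|S|$ at $o$. Let $b$ be obtained by adding $1/(2n)$ at every point and subtracting $1/2$ at $o$, and let $\OPT$ be the minimum cost of a flow for $b$.

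A \emph{potential} is a real vector $y$ on the vertices of a network. We write $(By)_{(v,w)}=y_v-y_w$. The dual problem is to maximize $b^\top y$ subject to $c-By\ge0$, where $c$ denotes the costs.

\begin{lemma}\label{lem:red}
(i) Minimum-cost many-to-many matching reduces in $O(n\log n)$ time to matching with penalties.
(ii) Some optimal flow for $b$ is supported on a spanning tree $\mathcal T^*$ of $G_0$. The optimal dual solution $y^*$ with $y^*_o=0$ is unique, and every $y$ that satisfies the constraints of $\mathcal T^*$ has $|y_v-y_o-y^*_v|\le 2n(\OPT-b^\top y)$ for all $v$.
(iii) An uncapacitated network that has a flow for $b$ also has an integral flow for $b^0$.
\end{lemma}
\begin{proof}
(i) This is known \cite{EM,BMS,BX}. Let the penalty of a point be its distance to the other set. A minimal many-to-many matching is a union of stars, and keeping one pair of each star gives a matching with penalties of no greater cost. Conversely, join each unmatched point to its nearest neighbor in the other set.

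(ii) Take a basic optimal flow. The flow on a tree arc is the absolute supply of the side that does not contain $o$. This supply is an integer plus $j/(2n)$ with $1\le j\le n$, so the flow is at least $1/(2n)$. Hence the slacks of $y$ on $\mathcal T^*$ sum to at most $2n(\OPT-b^\top y)$, while those of $y^*$ vanish.

(iii) A flow exists if and only if every vertex set without outgoing arcs has non-positive supply. On any set, $b$ differs from the integer $b^0$ by at most $1/2$.
\end{proof}

We use the following known results, on graphs of size $n^{1+o(1)}$ with polynomially bounded capacities. Throughout, $\gamma=n^{o(1)}$ is large enough for all of them, and $\gamma\ge2^{\sqrt{\log n}}$.

\begin{description}
\item[Min-ratio cuts \cite{vdB}.] Fix a threshold $\eta$. Consider a graph with capacities $u$, a polynomially bounded vector $g\perp\mathbf 1$ and a potential $z$. Under edge updates and changes to $g$, one can deterministically maintain a vertex set $X$ and a number $\bar u\ge\|B\mathbf 1_X\|_u$ with $g(X)/\bar u\le\gamma^{-1}\min_{z'}\langle g,z'\rangle/\|Bz'\|_u$. One can query $z$, and add $a\mathbf 1_X$ to $z$ for $0<a\le1/\bar u$. Each addition \emph{reports} every edge for which $u_e(Bz)_e$ has changed by $\eta$ or more since it was last inserted or reported. The amortized time and number of reports per operation are at most $\gamma/\eta$.
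\item[Tree cut sparsifiers \cite{vdB,GRST}.] Under edge updates, one can deterministically maintain, in amortized time $\gamma$, a capacitated tree on a superset of the vertices. For any two disjoint vertex sets, the minimum cut in the tree is between $1$ and $\gamma$ times that in the graph. For unit capacities, the tree can be rooted with depth $O(\log n)$ \cite{GRST}.
\item[Minimum-cost flow \cite{Chen,vdB}.] With polynomially bounded integer data and $k$ arcs, optimal primal and dual solutions can be computed in $k\gamma$ time.
\item[Expander decomposition \cite{SW}.] From a multigraph with $k$ edges, one can remove $O(\phi k\log^3k)$ edges so that, with high probability, every component has conductance at least $\phi$. This takes $O((k/\phi)\cdot poly(\log n))$ time.
\item[String graphs \cite{FP}.] An intersection graph of $k$ curves in the plane with no clique of size $s$ has chromatic number $(\log k)^{O(\log s)}$.
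\item[Online set cover \cite{Alon}.] Given a set system with at most $k$ sets and $k$ elements, a deterministic polynomial-time algorithm covers the elements of any sequence as they arrive. It buys $O(\log^2k)$ times the optimal number of sets.
\end{description}

\section{An Exact Algorithm}\label{sec:exact}
In this section, we prove the following theorem.

\begin{theorem}\label{thm:main}
Matching with penalties for $n$ points in the plane with arbitrary real coordinates can be solved exactly by a Las Vegas algorithm in $n^{1+o(1)}$ expected time. Hence, the same holds for minimum-cost many-to-many matching and for minimum-cost bipartite perfect matching.
\end{theorem}

The second sentence follows from Lemma~\ref{lem:red}(i) and, for perfect matching, by taking large penalties.

Let $\Gamma=2^{\lceil\sqrt{\log n}\rceil}$. A \emph{group of size $N$} consists of sets $P\subseteq S$ and $Q\subseteq T$, each with at most $N$ points, that are separated by a vertical line. A \emph{rectangle} is a product $P'\times Q'\subseteq P\times Q$, and its size is $|P'|+|Q'|$. A \emph{link} is a rectangle with functions $\alpha$ on $P'$ and $\beta$ on $Q'$ such that $\alpha(p)+\beta(q)\le d(p,q)$. The next lemma, proved in Section~\ref{sec:geo}, contains all the geometry that we need.

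\begin{lemma}\label{lem:geo}
There is a constant $C_0$ such that, for a group of size $N\ge\Gamma^{C_0}$, one can compute the following in $N\Gamma^{O(1)}$ time: a partition of $P\times Q$ into $\Gamma^{O(1)}$ \emph{cells}, a \emph{conflict} graph on the cells, a partition of each cell into links of total size $N\Gamma^{O(1)}$, and $\Gamma^{O(1)}$ \emph{blocks}, which are rectangles with at most $N/\Gamma$ points on each side. They have these properties.
\begin{enumerate}
\item[(a)] If $(p,q)$ and $(p',q')$ lie in links $(\alpha,\beta)$ and $(\alpha',\beta')$ of conflicting cells, then
\[\alpha(p)+\beta(q)+\alpha'(p')+\beta'(q')\ge d(p,q')+d(p',q).\]
\item[(b)] If a set of cells has no $s$ pairwise conflicting members, then there are $\Gamma(\log n)^{O(\log s)}$ blocks such that each of these cells lies in one of them.
\end{enumerate}
\end{lemma}

\subsection{The Network and Its Barrier}
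We maintain a network $G$, a \emph{scale} $t>0$ and a potential $z$, such that the \emph{slack} $\sigma=tc-Bz$ is positive on $G$. The vector $z/t$ approximates $y^*$. The \emph{true slack} of an arc $(v,w)$ of $G_0$ is $tc(v,w)-z_v+z_w$, whether or not this arc is in $G$. Initially, $1/t$ exceeds all costs of $G_0$, and $z$ is $-1$ on $S$, $1$ on $T$ and $0$ at $o$. All true slacks then lie in $[1,3]$.

The arcs at $o$ are inserted into $G$ directly. To handle the pairs, split the points by a vertical median line, create two groups for the pairs that it separates, and recurse on both halves. These \emph{initial} groups have total size $O(n\log n)$.

\paragraph*{CREATE.} A group of size $N<\Gamma^{C_0}$ inserts all its pairs into $G$ as direct arcs, omitting duplicates. A larger group applies Lemma~\ref{lem:geo}. For each link it computes the \emph{margin}, which is the minimum of $t(\alpha(p)+\beta(q))-z_p+z_q$ over its pairs. A cell having a link of margin less than $1/(2n)$ is opened, as described below. The other cells become \emph{live}. For each link of a live cell, add two vertices $h,h'$, arcs $(p,h)$ of cost $\alpha(p)$, a \emph{middle arc} $(h,h')$ of cost $0$, and arcs $(h',q)$ of cost $\beta(q)$. Choose $z_h$ and $z_{h'}$ so that every new slack is at least a third of the margin. Finally, refresh the group, as described below.

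\paragraph*{OPEN.} To \emph{open} a cell, remove its arcs and present it to the group's own instance of online set cover, whose sets are the blocks. For each block that is bought, create a group of size $N/\Gamma$. We call it an \emph{ordinary} child.

\medskip
A group of size $N$ has \emph{weight} $\omega=N\Gamma^{C_1}$, where the constant $C_1$ makes $\omega$ at least the number of its arcs. Let $r=\lceil30\ln n\rceil$. The slack of a live cell $f$ is the soft minimum
\[\sigma_f=\Big(\sum_{e\text{ a middle arc of }f}\sigma_e^{-r}\Big)^{-1/r}.\]
A \emph{triangle} $\Delta$ consists of three pairwise conflicting live cells of a group, and $\sigma_\Delta$ is the sum of their slacks. It has an \emph{anchor} $A_\Delta$, which initially equals $\sigma_\Delta$. The barrier $\Phi$ is the sum of the following terms, where $\lambda=n^{o(1)}$ is fixed in Lemma~\ref{lem:family}:
\begin{align*}
&\ln(8n^6/\sigma_e)+1/(n\sigma_e)&&\text{for each arc }e,\\
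&\omega\ln(8n^6/\sigma_f)&&\text{for each live cell }f,\\
&220\,\omega\ln(8n^6/\sigma_\Delta)+10^4\lambda N\max(0,\,0.99-\sigma_\Delta/A_\Delta)^2&&\text{for each triangle }\Delta.
\end{align*}
We call the last summand the \emph{ramp} of $\Delta$. Progress is measured by
\[\Psi=t\cdot\OPT-b^\top z+\Phi.\]

Let $x=-\partial\Phi/\partial\sigma$. Then $x_e=1/\sigma_e+1/(n\sigma_e^2)$, except that a middle arc $e$ of a cell $f$ has the additional term
\begin{equation}\label{eq:x}
\Big(\frac{\sigma_f}{\sigma_e}\Big)^{r+1}\Big(\frac{\omega}{\sigma_f}+\sum_{\Delta\ni f}a_\Delta\Big),
\qquad\text{where } a_\Delta=-\frac{\partial\Phi}{\partial\sigma_\Delta}\ge\frac{220\,\omega}{\sigma_\Delta}.
\end{equation}
The numbers $(\sigma_f/\sigma_e)^r$ sum to $1$ over the at most $n^2$ middle arcs of $f$. By the power mean inequality, the numbers $(\sigma_f/\sigma_e)^{r+1}$ sum to a value in $[0.9,1]$.

\subsection{The Main Procedure}
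We store an approximation $u$ of $x$. An \emph{update} is an insertion or deletion of an arc, or a recomputation of some $u_e$. The steps of the algorithm report arcs whose slacks have moved. When an arc $e$ is reported, we compute $\sigma_e$ and delete $e$ if $\sigma_e\ge n^6$. Otherwise, we recompute $u_e$ from $\sigma_e$ and the stored values of $\sigma_f$ and $a_\Delta$.

After every $\omega$ reports of its arcs, a group with live cells is \emph{refreshed}. We compute all its slacks, delete the cells with $\sigma_f\ge n^6/2$ and the arcs with $\sigma_e\ge n^6$, and recompute all its stored values. A refreshed group is \emph{dirty} until it has been inspected.

\paragraph*{INSPECT.} Refresh the group. Then repeatedly apply the first of the following rules that applies, until none does. Finally, recompute the stored values and declare the group clean.
\begin{enumerate}
\item[R1.] If $\sigma_\Delta>1.01A_\Delta$ for a triangle $\Delta$, set $A_\Delta=\sigma_\Delta$.
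\item[R2.] If $\sigma_\Delta\le0.95A_\Delta$ for a triangle $\Delta$, remove a cell of $\Delta$ and create a group of size $N/\Gamma$ on a block containing it. We call it a \emph{forced} child.
\item[R3.] If a live cell $f$ is in no triangle $\Delta$ with $\sigma_\Delta\le10\sigma_f$, open $f$.
\end{enumerate}

We run the min-ratio cut structure on $G$ with capacities $u$, vector $g=B^\top u-b$ and threshold $\eta$. The parameters $\kappa,\eta,\rho$ are fixed below.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{The} \emph{match} \textbf{procedure.} Repeat the following.
\begin{enumerate}
\item If $g(X)/\bar u\le-\kappa$, make a \emph{cut step}: add $(\eta/\bar u)\mathbf 1_X$ to $z$ and handle the reports.
\item Otherwise, the state is \emph{centered}. If there are dirty groups, inspect all of them.
\item Otherwise, the state is \emph{settled}. Make a \emph{cost step} and handle the reports, or stop, as specified by Lemma~\ref{lem:cost}.
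\end{enumerate}}}
\medskip

A run is abandoned if the total weight of all groups is about to exceed a bound $m=n^{1+o(1)}$, or if it exceeds a time limit $n^{1+o(1)}$. We choose $m$ large enough to count the arcs at $o$ as well.

For the analysis, extend $y^*$ to a link by $y^*_h=\max_p(y^*_p-\alpha(p))$ and $y^*_{h'}=\min_q(y^*_q+\beta(q))$, over the arcs that are present. At a centered state, these ranges are non-empty by Lemma~\ref{lem:inv}(iii) below. Put $s^*=c-By^*$ and $W=\|s^*\|_u$. The next lemma is proved in Section~\ref{sec:DS}.

\begin{lemma}\label{lem:cost}
There are $K,\Lambda=n^{o(1)}$, determined by $n$ and $m$ alone, with the following property for all $\eta,\rho=n^{-o(1)}$ such that $\rho\le\eta/\Lambda$. At each settled state, a data structure either stops and returns a potential $\bar y$ with $c=B\bar y$ on $G$, or makes a step $(t,z)\to(t+\tau,z+\tau\bar y)$ with $\tau>0$ and $\tau\|c-B\bar y\|_u\le\rho$. Call the step \emph{good} if $\tau W\ge\rho/K$, and let $U$ be the number of updates. Apart from a failure event of probability $n^{-\Omega(1)}$:
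\begin{enumerate}
\item[(i)] The expected number of steps that are not good is at most $\Lambda(m+\E U)$.
\item[(ii)] A step reports at most $\rho\Lambda/\eta$ arcs in expectation. Between two updates of an arc $e$, cost steps change $\sigma_e$ by at most $3\eta/u_e$.
\item[(iii)] The expected time is $mn^{o(1)}$, plus $n^{o(1)}$ per step, update and query of a value $z_v$.
\end{enumerate}
\end{lemma}

We analyze a run up to the first failure. Set $\epsilon=1/(28K)$, $\kappa=\epsilon/\gamma$ and $\eta=\kappa/(C_2\lambda\log n)$, where $C_2$ is a large constant. At a centered state,
\begin{equation}\label{eq:center}
|\langle B^\top u-b,z'\rangle|\le\epsilon\|Bz'\|_u\qquad\text{for every potential }z'.
\end{equation}
An arc of $G_0$ is \emph{represented} if it is in $G$, or if $G$ has a path through a link between its endpoints. Such a path costs no more than the arc.

\begin{lemma}\label{lem:inv}
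(i) We always have $|x_e-u_e|\le\kappa u_e/2$. Between refreshes, each $\sigma_f$ changes by a factor of $1\pm O(\eta)$.
(ii) All arcs of $\mathcal T^*$ are represented, and an arc that is not represented has true slack at least $1$. Moreover, $0\le\Psi\le n^3$, $n^{-4}\le\sigma_e\le2n^6$ and $|z_v-z_o-ty^*_v|\le2n^4$ for every point $v$.
(iii) At a centered state, $G$ has a flow $\hat x$ for $b$ with $|\hat x-u|\le\epsilon u$. All slacks and true slacks are then at least $1/(2n)$.
\end{lemma}
\begin{proof}
We argue by induction over the operations.

(i) Between two updates of $e$, the slack $\sigma_e$ changes by $O(\eta/u_e)$. As $u_e=\Omega(1/\sigma_e)$, this is a factor of $1\pm O(\eta)$. For a middle arc of $f$, \eqref{eq:x} gives $u_e=\Omega(\omega\sigma_f^r/\sigma_e^{r+1})$. So $\sigma_e^{-r}$ changes by $O(r\eta/\omega)\sigma_f^{-r}$ in such an interval. Between two refreshes, the arcs of the group have at most $2\omega$ such intervals in total. A deleted middle arc contributed at most $0.6^r\sigma_f^{-r}\le n^{-15}\sigma_f^{-r}$. Hence $\sigma_f$ changes by a factor of $1\pm O(\eta)$. The ramp then changes $a_\Delta$ by $O(\eta\lambda N/\sigma_\Delta)$, which is $O(\eta\lambda)a_\Delta$. So $x_e$ changes by a factor of $1\pm O(\eta(r+\lambda))$.

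(ii) All terms of $\Phi$ are non-negative. As the arcs of $\mathcal T^*$ are represented, their true slacks are positive, so $t\cdot\OPT-b^\top z\ge0$. A group adds $\omega\Gamma^{O(1)}$ to $\Psi$ when it is created. Deletions and the rule R1 do not increase $\Psi$. A step increases it by at most $1$, by Lemma~\ref{lem:step} below. The limits on a run thus give $\Psi\le n^3$. This implies $\sigma_e\ge n^{-4}$ and, by Lemma~\ref{lem:red}(ii), the bound on $z$.

The pairs of a cell that is opened or removed by R2 are taken over by a child. So an arc ceases to be represented only at a moment when its true slack is at least $n^6/2$. At that moment, $t$ times its slack under $y^*$ is at least $n^6/2-4n^4$. Therefore it is not in $\mathcal T^*$, and its true slack stays above $n^6/2-8n^4$ forever.

(iii) By linear programming duality, \eqref{eq:center} yields $\hat x$. The network is acyclic, so $\hat x_e\le n+1$. Hence $1/\sigma_e\le x_e\le2n$. The bound on true slacks follows from (ii).
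\end{proof}

\subsection{Why Underestimated Costs Do No Harm}
Call a vector $s$ on the arcs of $G$ \emph{admissible} if it is non-negative outside the middle arcs, and $s_e+s_{e'}\ge0$ for any middle arcs $e,e'$ of conflicting cells. On a middle arc, $s^*$ equals $\alpha(p)+\beta(q)-y^*_p+y^*_q$ for some pair of the link. Since $y^*$ is feasible for $G_0$, Lemma~\ref{lem:geo}(a) shows that $s^*$ is admissible.

\begin{lemma}\label{lem:safe}
At a settled state, $\langle u,s\rangle\ge\|s\|_u/6$ for every admissible $s$.
\end{lemma}
\begin{proof}
For a cell $f$, let $\delta_f$ be the largest of $0$ and the values $-s_e$ on its middle arcs. If $\delta_f>0$, then $s\ge\delta_f$ on all middle arcs of the cells that conflict with $f$. So a triangle has at most one such cell. Let $\delta_\Delta$ be the largest $\delta_f$ in $\Delta$.

By \eqref{eq:x}, the terms with coefficient $a_\Delta$ contribute at least $1.8a_\Delta\delta_\Delta$ to the positive part of $\langle x,s\rangle$, and at most $a_\Delta\delta_\Delta$ to its negative part. The other terms of $x$ on the middle arcs of $f$ sum to at most $4\omega/\sigma_f$, because there are at most $\omega$ arcs and $\sigma_e\ge\max(\sigma_f,1/(2n))$. The group is clean, so R3 and Lemma~\ref{lem:inv}(i) give a triangle $\Delta\ni f$ with $\sigma_\Delta\le11\sigma_f$. Then $4\omega/\sigma_f\le0.2a_\Delta$. Each triangle is used in this way by at most one cell with $\delta_f>0$.

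Hence the negative part is at most $1.2/1.8$ of the positive part, and $\langle x,s\rangle\ge\|s\|_x/5$. Now apply Lemma~\ref{lem:inv}(i).
\end{proof}

\begin{lemma}\label{lem:step}
A cut step decreases $\Psi$ by at least $\kappa\eta/2$. A good cost step decreases it by at least $\rho/(14K)$. Any other cost step increases it by at most $\rho$.
\end{lemma}
\begin{proof}
The gradient of $\Psi$ in $z$ is $B^\top x-b$. The displacement $z'$ of a cut step has $\langle g,z'\rangle\le-\kappa\eta$ and $\|Bz'\|_u\le\eta$. So the first claim follows from Lemma~\ref{lem:inv}(i).

Along a cost step, with $\bar c=c-B\bar y$, the derivative of $\Psi$ in $t$ is
\[\OPT-b^\top\bar y-\langle x,\bar c\rangle=-\langle u,s^*\rangle+\langle B^\top u-b,\bar y-y^*\rangle+\langle u-x,\bar c\rangle.\]
We have $B(\bar y-y^*)=s^*-\bar c$. By \eqref{eq:center} and Lemma~\ref{lem:safe}, the derivative is at most $-W/7+2\epsilon\|\bar c\|_u$. Thus the step changes $\Psi$ by at most $-\tau W/7+\rho/(14K)$.
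\end{proof}

\subsection{Running Time}
\begin{lemma}\label{lem:family}
We can choose $\lambda=n^{o(1)}$ so that the following holds. A group of size $N$ and its descendants through ordinary children have total weight at most $\lambda N$, and their creation adds at most $\lambda N$ to $\Psi$.
\end{lemma}
\begin{proof}
When a group is created, all true slacks are at least $1/(2n)$. By Lemma~\ref{lem:geo}(a), the margins of two links in conflicting cells sum to at least $1/n$. So the cells opened at creation are pairwise non-conflicting.

Whenever R3 is applied, every triangle of the group has $0.95A_\Delta<\sigma_\Delta\le1.01A_\Delta$. Anchors never decrease. Thus, from one application of R3 to any later one, $\sigma_\Delta$ retains at least a $0.94$ fraction of its value.

Let $f_1,\dots,f_s$ be pairwise conflicting cells that are opened by R3 in this order. For $i\le s-2$, let $\theta_i$ be the least slack of a triangle within $\{f_i,\dots,f_s\}$ just before $f_i$ is opened. At that moment, every triangle $\{f_i,f_j,f_k\}$ with $j,k>i$ has slack at least $\theta_i$ and more than $10\sigma_{f_i}$. So $\sigma_{f_j}+\sigma_{f_k}\ge0.9\theta_i$. Summing over three pairs, every triangle within $\{f_{i+1},\dots,f_s\}$ has slack at least $1.35\theta_i$. Hence $\theta_{i+1}\ge0.94\cdot1.35\,\theta_i>1.26\,\theta_i$. All $\theta_i$ lie in $[1/n,3n^6]$, so $s=O(\log n)$.

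By Lemma~\ref{lem:geo}(b) and the guarantee of online set cover, a group has $\Gamma(\log n)^{O(\log\log n)}$ ordinary children. Each is smaller by a factor of $\Gamma$, so there are at most $\sqrt{\log n}+1$ generations. Their total size is $N\exp(O(\sqrt{\log n}(\log\log n)^2))$. Finally, a group of size $N'$ has weight $N'\Gamma^{O(1)}$ and adds $N'\Gamma^{O(1)}$ to $\Psi$, since its slacks are at least $1/(6n)$ and its ramps start at zero.
\end{proof}

\begin{lemma}\label{lem:time}
For suitable $m$, $\rho$ and time limit, a run stops within its limits with probability at least $1/2$.
\end{lemma}
\begin{proof}
Let $\bar m=O(\lambda n\log n)$ bound the sum of three quantities: the initial value of $t\cdot\OPT-b^\top z$, the terms of the arcs at $o$, and $\lambda N$ over the initial groups. Set $m=100\bar m$. Let $M$ be the sum of $\lambda N$ over the forced groups. The total weight of all groups is at most $\bar m+M$.

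Let $I$, $Y$ and $Z$ count the cut steps, the good cost steps and the other cost steps. An application of R2 in a group of size $N$ removes a ramp of value at least $10^4\cdot0.04^2\lambda N=16\lambda N$. Lemmas~\ref{lem:step} and~\ref{lem:family} therefore give
\begin{equation}\label{eq:budget}
0\le\Psi\le\bar m-15M-\frac{\kappa\eta}{2}I-\frac{\rho}{14K}Y+\rho Z.
\end{equation}

A refresh and the ensuing inspection make $O(\omega)$ updates, apart from those for new groups. They follow the creation of the group or $\omega$ reports. So $U$ is $O(m)$ plus a constant times the number of reports. By Lemma~\ref{lem:cost},
\[\E Z\le\Lambda'\big(m+\E I+\rho\,\E[Y+Z]\big)\]
for some $\Lambda'=O(\gamma\Lambda^2/\eta)$ that does not depend on $\rho$ and is at least $\Lambda$. Set $\rho=\kappa\eta/(100K\Lambda')$. Then
\[\rho\,\E Z\le\frac{\kappa\eta}{50}(m+\E I)+\frac{\rho}{50K}\E Y,\]
and \eqref{eq:budget} yields
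\[15\,\E M+\frac{\kappa\eta}4\E I+\frac{\rho}{28K}\E Y\le3\bar m.\]
Thus $\E[\bar m+M]\le1.2\bar m$, and the expected numbers of steps and updates are $n^{1+o(1)}$. So is the expected time, because the rules of an inspection take $\Gamma^{O(1)}$ time, apart from removing arcs and creating groups. Markov's inequality completes the proof.
\end{proof}

\subsection{Recovering the Matching}
Suppose that the run stops with $c=B\bar y$ on $G$. Then all flows for $b$ in $G$ have the same cost. Routing the optimal flow of $G_0$ through $G$ shows that this cost is at most $\OPT$. Hence $\langle\hat x,s^*\rangle\le0$ for the flow $\hat x$ of Lemma~\ref{lem:inv}(iii). By Lemma~\ref{lem:safe}, $s^*=0$. The points and $o$ are connected in $G$, so $\bar y-\bar y_o=y^*$ on them.

We build a network $G'$ of size $n^{1+o(1)}$. It contains the direct arcs of $G$ and the arcs at $o$ that remain in $G$. For each ordered pair $(f,f')$ of conflicting live cells, it has one more vertex. This vertex has an arc from every $p\in S$ that has an arc in $f$, and an arc to every $q'\in T$ that has an arc in $f'$. Since $\hat x>0$, such arcs of $G$ extend to paths through links, and $s^*=0$ on these paths. By Lemma~\ref{lem:geo}(a), the pair $(p,q')$ is tight for $y^*$.

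Next, we show that $G'$ has a flow for $b$. Let $w_f$ be the total of $\hat x$ on the middle arcs of $f$. For an independent set $\mathcal I$ of the conflict graph, consider the vector that is $-1$ on the middle arcs of $\mathcal I$, $1$ on those of the neighbors of $\mathcal I$, and $0$ elsewhere. It is admissible. By Lemma~\ref{lem:safe}, the neighbors of $\mathcal I$ have at least as much total $w$ as $\mathcal I$. This is Tutte's condition for the existence of non-negative edge weights $w_{ff'}$ with $\sum_{f'}w_{ff'}=w_f$ for all $f$ (see \cite{Sch}). Send a $w_{ff'}/w_f$ fraction of the flow entering $f$ through the vertex $(f,f')$, and use it to replace a $w_{ff'}/w_{f'}$ fraction of the flow leaving $f'$. This is the required flow.

By Lemma~\ref{lem:red}(iii), one maximum flow computation finds an integral flow for $b^0$ in $G'$. It decomposes into tight arcs of $G_0$, and so gives an optimal matching with penalties.

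Finally, we verify the answer in $O(n\log n)$ time. We check that the arcs used are tight for $\bar y$, and we check that $\bar y$ is feasible for $G_0$ using an additively weighted Voronoi diagram \cite{For}. If a run fails or is abandoned, we start again. This proves Theorem~\ref{thm:main}.

\section{Cells, Links and Blocks}\label{sec:geo}
In this section, we prove Lemma~\ref{lem:geo}. By symmetry, let $P$ lie to the left of the separating line and $Q$ to its right.

All combinatorial choices, including the median splits of Section~\ref{sec:exact}, are made for a symbolically perturbed copy of the input \cite{Yap}. The subdivision below is shifted by a further generic infinitesimal. Thus no point lies on a boundary, and no line through two points passes through a vertex. This costs only a constant factor, since each test involves polynomials of constant degree in a constant number of coordinates. The functions $\alpha$ and $\beta$ are computed from the unperturbed points. The formulas for them are continuous in the coordinates, so the inequalities that we prove hold in the limit.

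\subsection{Tiles and Cells}
Let $\xi=1/(6\Gamma)$. Enclose the points in a box, and subdivide each side of the separating line as in \cite{Wil}. Two lines cut a convex region into four parts with equally many points, up to an additive constant, and they can be found in linear time \cite{Meg}. Any further line misses one of the parts. After $j$ rounds, a line meets at most $3^j$ of the $4^j$ regions. Choose the least $j$ with $(3/4)^j\le\xi/2$.

Draw vertical lines through all vertices. Add further vertical lines so that every \emph{slab} between two consecutive ones has at most $\xi N$ points. We call these lines, including the separating line, \emph{columns}. The resulting $\Gamma^{O(1)}$ trapezoids are the \emph{tiles}. The \emph{zone} of a line is the set of tiles that it meets. If $C_0$ is large enough, a zone contains at most $\xi N$ points on each side.

The corners of the tiles are called \emph{pegs}. We also put a peg wherever a line through two pegs off the separating line meets the separating line. The pegs divide each column into \emph{gaps}. The \emph{type} of a segment from the left side to the right side records the tiles of its endpoints, and which pegs lie above its supporting line. A \emph{cell} is the set of all pairs of one type. Its type determines its zone, and which tiles lie above or below its lines.

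As seen from within one gap of the separating line, the pegs off that line have a fixed order by slope. So, given the two tiles, a type is determined by the sides of four pegs: the ends of the gap, and two pegs that are consecutive in this order. In particular, there are $\Gamma^{O(1)}$ cells.

Two cells \emph{conflict} if every segment of the one type crosses every segment of the other, and all slopes of one type exceed those of the other. This refers to all segments of these types, not only those between input points. It is a condition of constant size, and can be tested in constant time.

\subsection{Links}
Given the two tiles, the side of a peg $a$ with respect to the line $pq$ is determined by comparing the slopes of $ap$ and $aq$. So a cell is defined by four comparisons between a number depending on $p$ and a number depending on $q$. A range tree partitions it into rectangles of total size $O(N\log^4N)$.

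Let $P'\times Q'$ be one of them. For a non-vertical line $h$, let $[p]$ be $1$ if $p$ is above $h$ and $0$ otherwise, and let $\chi_h(p,q)=|[p]-[q]|$. Crofton's formula states that $d(p,q)=\int\chi_h(p,q)\,dh$, where $dh$ is half the usual measure on angle and offset. Let $p_+$ be the highest point of $P'$ and $q_-$ the lowest point of $Q'$, in the direction of the upward normal of $h$. Define
\[\ell^{\downarrow}_h(p,q)=\chi_h(p,q_-)+\chi_h(p_+,q)-\chi_h(p_+,q_-).\]
If $h$ splits both $P'$ and $Q'$, this equals $[p]-[q]$. Otherwise, it equals $\chi_h(p,q)$. Exchanging highest and lowest gives $\ell^\uparrow_h$, which equals $[q]-[p]$ in the first case. Let $\ell^\downarrow$ and $\ell^\uparrow$ be the integrals over $h$. Each is at most $d(p,q)$, and each has the form $\alpha(p)+\beta(q)$.

These functions are easy to evaluate. With $\mathbf n_\theta$ the upward unit normal,
\[\int\chi_h(p,q_-)\,dh=\tfrac12\int_0^\pi|\langle p-q_-(\theta),\mathbf n_\theta\rangle|\,d\theta.\]
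The point $q_-(\theta)$ moves along the lower hull of $Q'$, and the inner product changes sign at most once, at the tangent from $p$. Prefix sums along the hull and a binary search give the value in $O(\log N)$ time. The other terms are similar.

Whether $\ell^\downarrow(p,q)\ge\ell^\uparrow(p,q)$ is one more comparison between a number depending on $p$ and one depending on $q$. We partition the rectangle accordingly, at the cost of another factor of $O(\log N)$. The parts are the links, and on each of them $\alpha(p)+\beta(q)=\max(\ell^\downarrow,\ell^\uparrow)$.

\begin{proof}[Proof of Lemma~\ref{lem:geo}(a)]
Let $R\ni(p,q)$ and $R'\ni(p',q')$ be rectangles of conflicting cells, before the last partition, where $R$ has the larger slopes. It suffices to show, for almost every line $h$, that
\[\ell^\downarrow_h(p,q)+\ell'^{\uparrow}_h(p',q')\ge\chi_h(p,q')+\chi_h(p',q),\]
where $\ell'$ refers to $R'$.

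Suppose that $h$ splits both sides of $R$. Then $R$ has a segment entirely above $h$, one entirely below $h$, and one that crosses $h$ downward. A segment of $R'$ meets the first two, so it crosses $h$. Its slope is smaller than that of the third, so it crosses downward. Hence $[p']=1$, $[q']=0$, and $h$ splits neither side of $R'$. Both sides of the inequality equal $[p]-[q]+1$.

The case in which $h$ splits both sides of $R'$ is symmetric. In all other cases, the left side is $\chi_h(p,q)+\chi_h(p',q')$. The claim then follows from the triangle inequality for $\chi_h$ through the common point of $pq$ and $p'q'$.
\end{proof}

\subsection{Blocks}
We describe the right side; the left side is symmetric. Number the slabs away from the separating line. For a cell $f$, let $\slab(f)$ be the slab containing the tile in which $f$ ends. We say that $f'$ is \emph{deeper} than $f$ if $\slab(f')>\slab(f)$.

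\begin{lemma}\label{lem:order}
A set of cells with no $s$ pairwise conflicting members can be split into $(\log n)^{O(\log s)}$ classes. Each class has a linear order $<$ with the following properties on both sides.
\begin{enumerate}
\item[(O1)] If $f<f'$, then at no column crossed by both does $f$ use a higher gap than $f'$.
\item[(O2)] Let $f'$ be deeper than $f$. If $f<f'$, the end tile of $f$ does not lie above the lines of $f'$. If $f>f'$, it does not lie below them.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{door} is a gap or a non-vertical side of a tile. The \emph{route} of $f$ is the sequence of doors that its segments cross, from the separating line to the end tile. It depends only on the type. Order the exits of a tile as follows: the bottom side, then the gaps of the far side from the bottom up, then the top side. Write $f\prec_+f'$ if neither route is a prefix of the other, and $f$ takes the lower door where they first differ. Define $\prec_-$ in the same way on the left side.

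Let $f\prec_+f'$, and take any segments of these types. They have a common $x$-coordinate, which we call a \emph{witness}, at which the first is below the second. If the first doors differ, the separating line is a witness. Otherwise, the segments enter some tile by the same door and leave it by different doors. The $x$-coordinate of the earlier of the two exits is then a witness.

\emph{Finding the order.} If $f\prec_+f'$ and $f'\prec_-f$, the two witnesses show that $f$ and $f'$ conflict. This relation is transitive, so we can split the cells into fewer than $s$ classes in which it does not occur.

Both $\prec_+$ and $\prec_-$ are interval orders: associate with a route the lexicographic interval of its extensions. We claim that their union is acyclic on a class. A shortest cycle alternates between the two orders and has length at least four, so it contains $f_1\prec_+f_2\prec_-f_3\prec_+f_4$. In an interval order, this implies $f_1\prec_+f_4$ or $f_3\prec_+f_2$. The first shortens the cycle, and the second is excluded in a class. Let $<$ be a linear extension of the union.

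\emph{Obtaining (O1).} Place the cells on the separating line in the order $<$. At each subsequent column, order the cells that cross it by their gaps, breaking ties by the previous order. Join the successive positions of each cell to form a curve. Two curves intersect exactly when the two cells violate (O1).

In that case, let $f<f'$. Neither route is a prefix of the other, so $f\prec_+f'$. There is a witness before the offending column, and at that column $f$ is above $f'$. So the cells conflict. The intersection graph therefore has no clique of size $s$, and we split the class using the theorem of Fox and Pach.

\emph{Obtaining (O2).} Suppose that $f<f'$, that $f'$ is deeper, and that the end tile of $f$ lies above the lines of $f'$. Then $f'$ never enters this tile and ends in a later slab, so neither route is a prefix of the other. Hence $f\prec_+f'$. At the witness, $f$ is below $f'$, and at its endpoint it is above. So the cells conflict.

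Now draw each $f$ as a horizontal segment whose height is its rank and whose length is $\slab(f)+1$. Shorten the segments slightly, those of higher rank by more. From the end of the segment of $f$, draw a vertical piece up to the highest $f'$ as above, if there is one. This piece meets only deeper cells $f''$ with $f<f''\le f'$. By (O1), both lower corners of the end tile of $f$ are above the lines of $f''$ too. So two curves intersect exactly when the cells violate the first part of (O2), and then they conflict. We apply the theorem of Fox and Pach again. The second part of (O2) and the left side are handled in the same way.
\end{proof}

For cells $f_-,f_+$ and a slab $j$, let $\mathcal R(f_-,f_+,j)$ be the set of tiles in slabs before $j$ whose lower corner nearest to the separating line is above the lines of $f_-$ and below those of $f_+$. Either cell may be absent, and then it imposes no condition. A \emph{standard set} is the union of a difference of two such sets, at most four zones and one slab, provided that it contains at most $6\xi N=N/\Gamma$ points. There are $\Gamma^{O(1)}$ standard sets, and we can enumerate them. A \emph{block} is the product of the points in a standard set on the left and the points in a standard set on the right.

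\begin{proof}[Proof of Lemma~\ref{lem:geo}(b)]
Fix a class from Lemma~\ref{lem:order}. We cut its order into $O(\Gamma)$ intervals such that the right end tiles of each interval lie in one standard set. Doing the same on the left and taking the common refinement gives $O(\Gamma)$ blocks for the class, as required.

Build a binary tree whose root is a deepest cell, and whose subtrees are built recursively from the cells before and after it. Let $f_-$ and $f_+$ be the ancestors of $f$ nearest to it in the order, below and above. The subtree of $f$ consists of the cells strictly between them. Put $\mathcal R_f=\mathcal R(f_-,f_+,\slab(f))$. By (O1), the sets of the two children of $f$ are disjoint subsets of $\mathcal R_f$. By (O2), we have two facts.
\begin{itemize}
\item A cell in the subtree of $f$ ends in $\mathcal R_f$, in $\slab(f)$, or in the zone of $f_-$ or $f_+$. Indeed, unless it ends in $\slab(f)$, both $f_-$ and $f_+$ are deeper than it.
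\item If a cell outside the subtree of $f$ ends in $\mathcal R_f$, then it ends in the zone of $f_-$ or $f_+$. Indeed, both are deeper than it, and it precedes $f_-$ or follows $f_+$. In the first case, its end tile has a corner above the lines of $f_-$ but does not lie above them. The second case is symmetric.
\end{itemize}
Thus, let $f'$ be a descendant of $f$. The cells in the subtree of $f$ but not in that of $f'$ end in the union of $\mathcal R_f\setminus\mathcal R_{f'}$, four zones and one slab. This union is standard if $\mathcal R_f\setminus\mathcal R_{f'}$ has at most $\xi N$ points.

Let the \emph{level} of $f$ be the number of points in $\mathcal R_f$ divided by $\xi N$, rounded down. It is at least the sum of the levels of the children, and it is at most $1/\xi$ at the root. Call $f$ \emph{special} if its level is positive and no child has the same level. A special node has two children of positive level, or its level exceeds the sum of the levels of its children. There are at most $1/\xi$ nodes of each kind.

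Removing the special nodes leaves $O(1/\xi)$ components. Each is either a whole subtree of level $0$, or the subtree of some $f$ minus the subtree of a special node of the same level. So each consists of at most two intervals and ends in a standard set. A special node is an interval by itself, and it ends in a single slab.
\end{proof}

\section{Data Structures}\label{sec:DS}
In this section, we prove Lemma~\ref{lem:cost}. Let $D=2^{\lceil\sqrt{\log n\log\gamma}\rceil}$, $L=\lceil\log_Dm\rceil$ and $k_j=D^{L-j}$ for $0\le j\le L+1$. Then $D$ and $\gamma^L$ are $n^{o(1)}$, $k_0\ge m$, and $k_{L+1}<1$.

We use $O(L)$ copies of the tree cut sparsifier, with all vertices reserved in advance. A copy is brought up to date only when it is needed, and otherwise stays frozen. The capacity of a tree edge is at least the total weight of the arcs whose tree paths use it. We equip every copy with three standard structures.
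\begin{itemize}
\item Top trees \cite{Top} compress the tree to $k$ given vertices in $O(k\log n)$ time, replacing each path by an edge of least capacity.
\item We can list the arcs that cross a tree edge in order of decreasing weight, in polylogarithmic amortized time per arc. To do so, keep a dynamic minimum spanning forest \cite{HDT} of the tree together with the graph, preferring tree edges and then heavy arcs. Delete the tree edge and its successive replacements, and then reinsert them.
\item An Euler tour tree stores an affine function of $t$ at each vertex, and supports additions to one side of a tree edge.
\end{itemize}
The direction $\bar y$ will be a sum of multiples of such sides. To add $a$ to $\bar y$ on a side at scale $t'$, we add the function $a(t-t')$ there. Then $z_v$ is the sum of these functions, the value held by the min-ratio cut structure, and an offset assigned when $v$ is first used. Thus cost steps change $z$ implicitly, and both $z_v$ and $\bar y_v$ can be queried in $n^{o(1)}$ time.

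The cost steps are divided into \emph{phases}. At the start of a phase, we compute a \emph{reference potential} $y^0$ and the vector $c^0=c-By^0$. If $c^0=0$, we stop and return $y^0$. Otherwise, let $\zeta=n^{-C_3}$, where the constant $C_3$ is so large that $\zeta\sum_eu_e\le n^{-5}$ always holds. If $t\|c^0\|_\infty<\zeta$, we make one step in the direction $y^0$ that brings this quantity to $\zeta$. We call this step a \emph{jump}. Let $t_0$ be the resulting scale, and \emph{mark} the arcs with $t_0|c^0_e|\ge\zeta$. At least one arc is marked. The phase ends when $t=2t_0$.

\subsection{The REFERENCE Data Structure}
This structure ignores the weights $u$. We begin with a routine that solves a system of difference equations in spite of a few outliers.

\begin{lemma}\label{lem:repair}
There is a power of two $\Lambda_0=(D\gamma)^{O(1)}$, with $\Lambda_0\ge D$, for which the following holds. Let $h$ be a vector supported on a set $E'$ of at most $2k$ arcs. In amortized time $kn^{o(1)}$, we can compute a potential $y$ and list the nonzero entries of $By$, of which there are $O(k\log n)$. With high probability, if $|h-By'|\le\vartheta$ on all but $k/\Lambda_0$ arcs for some $y'$ and $\vartheta$, then $|h-By|\le n^3\vartheta$ on all but $k/D$ arcs.
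\end{lemma}
\begin{proof}
Take the unit-capacity tree sparsifier of $G-E'$, and round its capacities up to integers. Contract every tree edge whose capacity is at least the number of ends of arcs of $E'$ below it. The remaining edges lie on the root paths of these ends, and have total capacity $O(k\log n)$. Replace each by as many parallel edges as its capacity, all with target $0$. Add the arcs of $E'$, with targets $h$. Call this multigraph $H$. A potential on $H$ lifts to a potential $y$ on $G$ for which $By$ has $O(k\log n)$ nonzero entries, and we can list them.

First, we show that some potential on $H$ meets all but $O(\gamma k/\Lambda_0)$ targets to within $\vartheta'=n^2\vartheta$. Let $J$ be the set of exceptional arcs for $y'$. Make $y'$ constant on each component of $G-E'-J$. This changes each value by $O(m\vartheta)$. For each component, take a minimum cut of the tree that separates it from the other vertices of $G$. These cuts have total capacity $O(\gamma|J|)$, and the potential extends to the tree so that it changes only across their edges. Whenever such an edge was contracted, shift the subtree below it to cancel the change. This spoils at most as many arcs of $E'$ as the capacity of the edge. The claim follows. Let $J'$ be the set of edges of $H$ whose targets are missed.

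Compute an expander decomposition of $H$ with $1/\phi=D\cdot poly(\log n)$, removing at most $k/(4D)$ edges. In a component with $k'$ edges, lazy random walks mix within $\ell=O(\phi^{-2}\log n)$ steps. Choose a root from the stationary distribution $\pi$, and run $O(k'\log n)$ walks of length $\ell$ from it. With high probability, every vertex $v$ is the end of some walk. Define the potential of $v$ by summing the signed targets along the first such walk.

From any root, a walk ends at $v$ with probability at least $\pi(v)/2$. So the walk chosen for $v$ uses $J'$ with probability at most $2/\pi(v)$ times the probability that a stationary walk uses $J'$ and ends at $v$. Multiply by the degree of $v$, and sum over all vertices and components. The expected number of edges with an endpoint whose walk uses $J'$ is $O(\ell|J'|)$. Every other edge that is neither in $J'$ nor removed meets its target to within $(2\ell+1)\vartheta'$.

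An arc outside $E'$ has a tree path of length $O(\log n)$. A tree edge lies on at most as many such paths as it has copies in $H$. Hence, for a suitable $\Lambda_0$, the expected number of arcs with $|h-By|>n^3\vartheta$ is at most $k/(2D)$. Repeat $O(\log n)$ times, and keep the trial in which the $(\lfloor k/D\rfloor+1)$-th largest entry of $|h-By|$ is smallest.
\end{proof}

At the start of a phase, we process the insertions and deletions of the previous phase one at a time. There are at most $2m$ of these in a run, and we number them. The reference potential is $y^0=y_0+\dots+y_L$. Level $j$ is rebuilt after every $\ell_j=\max(1,k_j/\Lambda_0)$ of these operations, and all later levels are rebuilt with it. The old $y_j$ is first undone in its frozen tree.

Level $j$ receives a set $E_j$ of at most $2k_j$ arcs, where $E_0$ consists of all arcs. Let $h$ be $c-B(y_0+\dots+y_{j-1})$ on $E_j$, and $0$ elsewhere. We compute $y_j$ by Lemma~\ref{lem:repair} with $k=k_j$. The set $E_{j+1}$ consists of the $\lfloor k_{j+1}\rfloor$ arcs with the largest values of $|h-By_j|$. Arcs inserted before the next rebuild of level $j$ are added to $E_{j+1}$, and there are at most $\ell_j-1\le k_{j+1}$ of them. We keep $c^0$ explicitly, in a search tree ordered by absolute value. The total time is $mn^{o(1)}$.

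\begin{lemma}\label{lem:marks}
With high probability, the total number of marks, and hence of phases, is $mn^{o(1)}$.
\end{lemma}
\begin{proof}
Let $\mu_i=\min_y\|c-By\|_\infty$ after operation $i$. Fix a build of level $j$, and any $i$ before its next rebuild. We claim that
\[|c-B(y_0+\dots+y_j)|\le n^{4(j+1)}\mu_i\quad\text{outside }E_{j+1}.\]
To see this, let $y'$ be a minimizer for $\mu_i$, minus $y_0+\dots+y_{j-1}$. By induction on $j$, we have $|h-By'|\le(1+n^{4j})\mu_i$, except on the at most $\ell_j-1\le k_j/\Lambda_0$ arcs that are deleted by operation $i$. Lemma~\ref{lem:repair} gives the claim. Its guarantee holds for all $y'$ at once, so it does not matter that $y'$ depends on later random choices.

Consider a phase with starting scale $t_0$. Look ahead to the first phase that starts at a scale $t>2n^{4L+10}t_0/\zeta$, and let $i$ be the number of operations by then. All slacks are at most $2n^6$, so $\mu_i\le2n^6/t$. Hence $n^{4(L+1)}\mu_i<\zeta/t_0$.

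Some operation occurs between the two phases, for otherwise the claim for $j=L$ would show that no arc is marked. Let $j$ be the first level that is rebuilt between them. By the claim for $j-1$, every marked arc lies in $E_j$ or in the support of one of $By_j,\dots,By_L$. These are $O(k_j\log n)$ arcs, and we charge them to that rebuild. The scale doubles in each phase, so a rebuild is charged by $O(L\log n)$ phases. Level $j$ is rebuilt $O(m/\ell_j)$ times, and $k_j/\ell_j\le\Lambda_0$. The last $O(L\log n)$ phases, for which we cannot look ahead, have at most $m$ marks each.
\end{proof}

\subsection{The DIRECTION Data Structure}
Within a phase, we use the direction $\bar y=y^0+z_0+\dots+z_L$. At the start of the phase, all $z_j$ are zero, and the marked arcs are treated as just updated. Let $F_j$ be the set of arcs updated in this phase since the last build of any level before $j$. Each level has a number $\nu_j$, which is initially $0$. Put $\nu_{-1}=n^{-5}/t_0$ and $\nu_{<j}=\nu_{-1}+\dots+\nu_{j-1}$.

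\paragraph*{BUILD$(j)$.} Let $h$ be $c-B(y^0+z_0+\dots+z_{j-1})$ on $F_j$, and $0$ elsewhere. Take the tree sparsifier of $G-F_j$ with weights $u$, and compress it to the endpoints of $F_j$. Choose a potential $z_j$ that minimizes, to within a factor of $2$,
\[\nu_j=\sum_{e\in F_j}u_e|h_e-(Bz_j)_e|+\sum_{\text{tree edges }vw}\mathrm{cap}(vw)\,|z_j(v)-z_j(w)|.\]
Extend $z_j$ to the whole tree so that it changes only across the edges kept by the compression. Reset all later levels to zero.

\medskip
This takes $|F_j|n^{o(1)}$ time, even for real $h$. To see this, first subtract the potential that makes all terms on a maximum-weight spanning forest vanish. Every other term is then at most the optimum, by summing around its fundamental cycle. So the objective is within a polynomial factor of the optimum, and we may round the targets to $O(\log n)$ bits. The rounded problem is the dual of a minimum-cost circulation problem.

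Let $g_j=h-Bz_j$ and $\bar c=c-B\bar y$. At the time of the build, $\|g_j\|_u\le\nu_j$. The build replaces the reduced cost by $g_j$ on $F_j$, and adds $g_j$ to it elsewhere. Consequently, if $F_{L+1}$ is empty, then $\bar c_e$ is the sum of $g_j(e)$ over the levels built since the last update of $e$. If $e$ has not been updated in the phase, we must add $c^0_e$. The latter terms have total norm at most $\nu_{-1}$. Thus $\|\bar c\|_u\le\nu:=\nu_{<L+1}$.

In the same way, the reduced cost given by the levels before $j$ has norm at most $\nu_{<j}$ outside $F_j$. Comparing with the potential $y^*$ gives $\min_{z'}\|h-Bz'\|_u\le W+\nu_{<j}$. Any potential on $G$ extends to the tree at a loss of a factor $\gamma$: separate each of its level sets by a minimum cut of the tree, choosing these cuts to be nested. Therefore, a build yields
\begin{equation}\label{eq:build}
\nu_j\le2\gamma(W+\nu_{<j}).
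\end{equation}

\paragraph*{STEP.} A cost step within a phase is performed as follows.
\begin{enumerate}
\item If $|F_{j+1}|>k_{j+1}$ for some $j$, build the first such level $j$. We call this a \emph{scheduled} build.
\item Move in the direction $\bar y$, with $\tau=\min(\rho/\nu,\,2t_0-t)$.
\item For each level with $\nu_j>0$, draw a sample with probability $p=\Theta(\rho\log n/\eta)$. To draw it, choose a term of $\nu_j$ with probability proportional to its value. If the term belongs to an arc, report that arc. If it belongs to a tree edge $vw$, choose $a$ uniformly from $(0,1)$, and report the arcs of the frozen graph that cross $vw$ and have weight at least $a\cdot\mathrm{cap}(vw)$.
\item Before the reports are handled, consider $j=L,\dots,0$ in turn. With probability $1/k_j$, try a new build of level $j$ in a second copy of the tree. Keep it only if the old $\nu_j$ exceeds $\nu_{-1}$ and the new one is at most half as large.
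\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Part 1 of STEP leaves $|F_j|\le k_j$ for all $j$, so $F_{L+1}$ is empty. Hence $\tau\|\bar c\|_u\le\rho$. A jump satisfies this inequality by the choice of $\zeta$. Let $U'$ be the number of updates and marks. By Lemma~\ref{lem:marks}, $U'\le U+mn^{o(1)}$.

(iii) Level $j$ has at most $U'/k_{j+1}$ scheduled builds, each taking $k_jn^{o(1)}$ time. The trials take $n^{o(1)}$ expected time per step. Undoing a level costs no more than building it. Each update is applied once to each copy of the tree, and each build removes and later restores $|F_j|$ arcs in one copy.

(ii) A sample reports at most one arc in expectation. If $e$ has not been updated since level $j$ was built, a sample from that level reports $e$ with probability at least $u_e|g_j(e)|/\nu_j$. The levels change $u_e\sigma_e$ in one step by at most $(\rho/\nu)\sum_ju_e|g_j(e)|$, where the sum is over these levels. So the probability that $e$ goes unreported while these changes add up to $\eta$ is at most $\exp(-p\eta/\rho)=n^{-\Omega(1)}$, with as large an exponent as we wish. The samples use fresh randomness, so this holds although the updates depend on earlier samples. The jumps and the terms $c^0_e$ contribute at most $2n^{-5}$ per phase, which is less than $\eta$ over a whole run.

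(i) Call level $j$ \emph{loose} if $\nu_j\ge4\gamma(W+\nu_{<j})$. Let $K=2(1+4\gamma)^{L+1}$. If no level is loose, then $\nu\le K\max(W,\nu_{-1})$. In that case, the step is good or ends the phase, because $\nu\le K\nu_{-1}$ implies $\rho/\nu\ge t_0$. Jumps and steps that end a phase number $mn^{o(1)}$, by Lemma~\ref{lem:marks}.

If level $j$ is loose during a step, then by \eqref{eq:build} a trial at level $j$ is made and kept with probability $1/k_j$. Lemma~\ref{lem:inv}(ii) gives $W\le n^{O(1)}/t_0$, so $\nu_j\le n^{O(1)}\nu_{-1}$. Every trial that is kept halves $\nu_j$, and only a scheduled build of level $j$ can increase it. So $O(\log n)$ trials are kept at level $j$ per scheduled build of that level. The expected number of steps with a loose level is therefore at most
\[\sum_{j=0}^Lk_j\cdot O(\log n)\cdot\frac{\E U'}{k_{j+1}}=O(LD\log n)\,\E U'.\]
This proves (i), for a value $\Lambda=n^{o(1)}$ that does not depend on $\eta$ or $\rho$.
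\end{proof}

\end{document}
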